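# Non-contractible components in the space of projective structures with discrete holonomy representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any compact Riemann surface of genus $g\ge 2$, and let $K(X)$ be the set of projective structures on $X$ with discrete holonomy. One component of the interior of $K(X)$ is the Bers slice, a copy of the Teichmüller space. We show that the others need not be contractible: for every $r$, infinitely many of them have $(3g-4)$-th Betti number at least $r$. The proof rests on a universality theorem. Up to change of marking, the projective structures on $X$ approximate every slice obtained by twisting a quasifuchsian group along a pants decomposition.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, and put $n=3g-3$. A projective structure on $S$ is an atlas with values in the Riemann sphere whose transition maps are Möbius transformations. It has an underlying complex structure and a holonomy representation $\pi_1(S)\to\mathrm{PSL}_2(\mathbf C)$. The Schwarzian derivative identifies the projective structures on a given Riemann surface $X$ with the space $Q(X)\cong\mathbf C^n$ of holomorphic quadratic differentials. Our subject is the set $K(X)\subset Q(X)$ of structures with discrete holonomy, and its interior $\operatorname{int}K(X)$ in $Q(X)$.

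The component of $\operatorname{int}K(X)$ containing $0$ is the Bers slice [Sh]. It is biholomorphic to the Teichmüller space $T(S)$, so it is a cell. There are infinitely many other components, called exotic ([M1], [G], [T]). Shiga and Tanigawa [ST] asked for their analytic properties, and showed that they resemble the Bers slice in several ways. Each consists of structures with quasifuchsian holonomy, is biholomorphic to a complex submanifold of $T(S)\times T(S)$, and is a domain of holomorphy.

Later work studies the accumulation of exotic structures ([Mc], [I1]), draws the components for punctured tori [KSWY], and describes their union by means of Lyapunov exponents [DD]; see the survey [D]. In one-dimensional slices of the representation space the quasifuchsian components are discs [Mc]. For compact surfaces, as far as we know, the following questions have remained open.

1. Is every component of $\operatorname{int}K(X)$ biholomorphic, or at least homeomorphic, to the Teichmüller space?
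2. If not, is the topology of the components bounded in terms of $X$?
3. Which other slices of the quasifuchsian space are reproduced inside $K(X)$?

The first two have negative answers on *every* $X$. We will show in Theorem 4.4 that, **for each $r$, infinitely many components $U$ of $\operatorname{int}K(X)$ satisfy**
$$\operatorname{rank}H_{3g-4}(U;\mathbf Z)\ge r .$$
In genus two the same holds for $H_1$. As for the third question, Theorem 4.3 shows that every *linear slice*, obtained by fixing the complex lengths of a pants decomposition and varying the complex twists, is a limit of pieces of $Q(X)$. Here $X$ and the slice are both arbitrary. The main theorem follows by finding linear slices in which cycles of quasifuchsian groups link compact cycles of representations that are not discrete and faithful.

Several ideas come from earlier work. For punctured tori, Bromberg [Br] used the intersection of the Maskit slice with a translate of its mirror image as a model near a cusp, and Ito [I2] obtained such intersections as limits of linear slices. Komori–Yamashita [KY] and Kabaya [Ka] found disconnected linear slices, the latter by relating them to exotic structures. Section 3 studies this intersection in dimension $n$, using Kra's plumbing coordinates [Kr] and the Dehn twist limits of Kerckhoff–Thurston [KT]. Section 4 glues projective pairs of pants, as in Gallo–Kapovich–Marden [GKM], and uses the principle that a heavily grafted surface is nearly flat (Gupta [Gu], Baba–Gupta [BG]). In [BG] the holonomy is fixed and the complex structure is approximated. Here the complex structure is prescribed exactly and a whole slice of holonomies is approximated.

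*Remark.* We obtain lower bounds for homology and do not determine the homotopy type of any exotic component. For $g\ge3$ we do not know whether the fundamental group can be non-trivial.

## 2. Notation and basic facts

Throughout, $\delta_1,\dots,\delta_n$ is a pants decomposition of $S$, and $\tau_j$ is the Dehn twist about $\delta_j$. For $m\in\mathbf Z^n$ we put $\tau^m=\tau_1^{m_1}\cdots\tau_n^{m_n}$. A scalar in place of a vector stands for the vector whose coordinates all equal it.

### 2.1 Projective structures and quasifuchsian groups

Let $Rep$ be the complex manifold of conjugacy classes of non-elementary representations $\pi_1(S)\to\mathrm{PSL}_2(\mathbf C)$. The discrete faithful representations form a closed subset $AH$ [C], and the quasifuchsian ones an open subset $QF\subset AH$. Both are invariant under change of marking.

We write $QF(Y,Z)$ for the simultaneous uniformization of $Y,Z\in T(S)$ [B]. It is holomorphic in $Y$ and antiholomorphic in $Z$, and its complex conjugate is $QF(Z,Y)$. For a mapping class $f$ we have $QF(fY,fZ)=QF(Y,Z)\circ f^{-1}$.

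Let $P(S)$ be the space of marked projective structures. The representation $QF(Y,Z)$ is the holonomy of a structure on $Y$ with univalent developing map. By Nehari's bound, the univalent structures over a compact subset of $T(S)$ form a compact subset of $P(S)$. Their holonomies lie in $AH$.

**Theorem 2.1** (Hejhal [H], Earle [E], Hubbard [Hu]). *The space $P(S)$ is a complex manifold. Its projection to $T(S)$ is holomorphic, with fibers $Q(X)$, and the holonomy map $\mathrm{hol}:P(S)\to Rep$ is locally biholomorphic.*

**Theorem 2.2** (Shiga–Tanigawa [ST]). $\operatorname{int}K(X)=Q(X)\cap\mathrm{hol}^{-1}(QF)$.

**Theorem 2.3** (Goldman [G], Tanigawa [T]). *Each component of $\mathrm{hol}^{-1}(QF)$ is mapped biholomorphically onto $QF$. The resulting holomorphic map $\Phi:QF\to T(S)$, which gives the underlying complex structure, is proper on the Fuchsian locus.*

On the Fuchsian locus, $\Phi$ is grafting along a fixed multicurve.

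### 2.2 The Maskit embedding

Let $\mathbf H$ be the upper half plane, and let $\Gamma(2)\subset\mathrm{PSL}_2(\mathbf Z)$ be the congruence subgroup of level two. Identify each open pair of pants with $\mathbf H/\Gamma(2)$, preserving orientation. The three simple geodesics joining distinct cusps are its *seams*.

A *standard coordinate* at a cusp is a coordinate $w$ on $\mathbf H$, obtained by applying an element of $\mathrm{PSL}_2(\mathbf Z)$, in which the cusp is $\infty$. The boundary loop acts by $w\mapsto w+2$. The two seams ending at the cusp lift to the lines $\operatorname{Re}w\in2\mathbf Z$ and $\operatorname{Re}w\in2\mathbf Z+1$.

Choose standard coordinates $w,w'$ on the two sides of each $\delta_j$, and glue by
$$w+w'=\mu_j. \tag{2.1}$$
If all $\operatorname{Im}\mu_j>2$, we may truncate the cusps at the heights $\operatorname{Im}\mu_j/2$ and obtain a projective structure on $S$. For every $\mu\in\mathbf C^n$, the same transition maps define a representation $\rho_\mu\in Rep$ in which all $\delta_j$ are parabolic. Its complex conjugate is $\rho_{\bar\mu}$.

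**Theorem 2.4** (Maskit [M2], Kra [Kr]). *Each $Y\in T(S)$ carries exactly one projective structure with univalent developing map for which all $\delta_j$ have parabolic holonomy. Its holonomy is $\rho_{\mu(Y)}$, where $Y\mapsto\mu(Y)$ is a biholomorphic map of $T(S)$ onto a domain $M\subset\mathbf C^n$.*

### 2.3 Twisting and linear slices

Suppose that a representation is non-elementary on each pair of pants. It is glued from these restrictions, and the gluing along $\delta_j$ can be changed by any element of the centralizer of the image of $\delta_j$. This operation is called *twisting*. Different elements give non-conjugate representations. Twisting by the image of $\delta_j$ itself is composition with $\tau_j$; this fixes the direction of our Dehn twists.

On $QF$, let $\ell_j$ be the holomorphic branch of the complex length of $\delta_j$ that is positive on the Fuchsian locus. It satisfies $\operatorname{Re}\ell_j>0$. For $\eta\in QF$ and $z\in\mathbf C^n$, let $\eta_z$ be obtained from $\eta$ by twisting through the complex distance $z_j$ along each $\delta_j$. The map $z\mapsto\eta_z$ is the *linear slice* through $\eta$. It has period $2\pi i$ in each variable, and adding $\ell_j$ to $z_j$ amounts to composing with $\tau_j$.

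We also need coordinates near the representations $\rho_\mu$. A non-elementary representation of a pair of pants can be deformed holomorphically, with its three boundary traces as local parameters. Gluing such deformations gives a holomorphic family $\rho_{t,0}$ through $\rho_0$, defined for small $t\in\mathbf C^n$, in which $t_j$ is the square of the complex length of $\delta_j$.

Let $\rho_{t,\mu}$ be its twist by the elements $\exp\bigl(\frac{\mu_j}2\log\rho_{t,0}(\delta_j)\bigr)$, where the logarithm is the branch which is nilpotent at $t=0$. Then $\rho_{0,\mu}=\rho_\mu$, and
$$\rho_{t,\mu}\circ\tau^m=\rho_{t,\mu+2m}. \tag{2.2}$$
If all $t_j\neq0$, then
$$\rho_{t,\mu}=\rho_{t,\mu'}\iff(\mu_j-\mu_j')\sqrt{t_j}\in4\pi i\mathbf Z\ \text{ for all } j. \tag{2.3}$$
A representation near $\rho_\mu$ is determined by its restrictions to the pants and by its gluing maps. Hence $(t,\mu)$ are holomorphic coordinates on a neighborhood in $Rep$ of any compact subset of $\{\rho_\mu\}$.

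### 2.4 Jenkins–Strebel differentials

**Theorem 2.5** (Jenkins, Strebel [St]; Hubbard–Masur [HM]). *Given $X\in T(S)$ and $n$ positive numbers, there is a unique holomorphic quadratic differential on $X$ whose regular vertical trajectories fill $n$ cylinders, homotopic to the $\delta_j$, with these numbers as heights. It depends continuously on the heights. A differential of this kind on $X$ is also determined by the circumferences of its cylinders.*

## 3. Linear slices with non-trivial homology

We first examine $M$ near the real subspace $\operatorname{Im}\mu=2$. There the gluing is governed by the way the seams fit together.

**Definition 3.1.** Let $x\in\mathbf R^n$ and $\operatorname{Re}\mu=x$. If $x_j$ is an integer, (2.1) joins the two seams on one side of $\delta_j$ to the two on the other side. The pairing depends on the parity of $x_j$. If $x_j$ is not an integer, no seams are joined across $\delta_j$. In this way the seams are assembled into arcs and closed curves. Let $A\subset\mathbf R^n$ be the set of $x$ for which there is at least one closed curve.

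The set $A$ is closed, contains $\mathbf Z^n$, and is invariant under $2\mathbf Z^n$.

**Lemma 3.2.** *If $x\notin A$, then $x+2i\in M$.*

*Proof.* In $\mathbf H/\Gamma(2)$, the three cusp neighborhoods $\operatorname{Im}w\ge1$ have disjoint interiors and touch only at the midpoints of the seams. For $\mu=x+2i$, the map (2.1) identifies their boundary horocycles in pairs. We shall move the resulting $n$ curves to remove the tangencies.

Since $x\notin A$, the seams form disjoint arcs. Orient one of them, and let $p_0,\dots,p_L$ be the successive points at which it meets the $n$ curves. Its $k$-th seam leads from $p_{k-1}$ to $p_k$. On a fixed small neighborhood of $p_k$, push the curve a distance $k\varepsilon$ in the direction of the arc, measured in standard coordinates. Do this for all arcs. The points involved are distinct, so the pushes extend to displacements of size $O(\varepsilon)$ of the whole curves.

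Near the $k$-th seam, the two curves are now horocycles at heights $1+k\varepsilon$ and $1-(k-1)\varepsilon$, each in its own standard coordinate. The horodiscs they bound are disjoint, because the product of these heights exceeds $1$ for small $\varepsilon>0$. Away from the seams the horocycles were already a definite distance apart. Thus the new curves bound three disjoint closed cusp neighborhoods in each pair of pants. Removing their interiors and gluing gives a projective structure with holonomy $\rho_\mu$.

Each lifted piece develops onto $\mathbf H$ with a family of disjoint Jordan domains removed. By (2.1), the neighboring piece across the boundary of such a domain $D$ lies in $\overline D$, and so do all the other domains removed from that neighbor. By induction along the tree of pieces, the developing map is injective. Theorem 2.4 now gives $\mu\in M$. ∎

The next lemma goes in the opposite direction.

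**Lemma 3.3.** *Suppose that $\rho_{x+iy}\in AH$, where $x,y\in\mathbf R^n$. Then every $y_j$ is non-zero. Suppose further that all $y_j>0$, and that the seams form a closed curve crossing $\delta_{j(1)},\dots,\delta_{j(L)}$ in this order. Then*
$$y_{j(1)}+\dots+y_{j(L)}\ge2L .$$

*Proof.* Each lift of a pair of pants to the universal cover has a stabilizer whose image is conjugate to $\Gamma(2)$. Its limit set is a circle. We use the theorem of Susskind and Swarup [SS]: if a discrete group has no parabolic subgroup of rank two, the limit sets of two geometrically finite subgroups meet exactly in the limit set of their intersection. So the circles of adjacent lifts meet in one point, and those of non-adjacent lifts are disjoint. In a standard coordinate, two adjacent circles are the lines $\operatorname{Im}w=0$ and $\operatorname{Im}w=y_j$. This proves the first claim.

For the second, lift the closed curve to an infinite sequence of distinct pants, with circles $C_0,C_1,\dots$. Let $w_k$ be the standard coordinate of the $k$-th one in which the lifted seam runs from $0$ to $\infty$. Write $Y_k$ for the number $y_j$ attached to the curve between the $k$-th and the $(k+1)$-st pants. Since the seams are joined, the next pair of pants has the standard coordinate $iY_k-w_k$, in which its seam runs from $\infty$ to $0$. Hence
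$$w_{k+1}=\frac1{w_k-iY_k}.$$

Let $p\in C_0$ be the point $w_0=0$, and write $w_k(p)=iq_k$. Then $q_0=0$ and $q_{k+1}=1/(Y_k-q_k)$. For $k\ge1$, the connected set $C_0\cup\dots\cup C_{k-1}$ contains both $p$ and the point $w_k=0$. It misses $C_{k+1}$, which is the line $\operatorname{Im}w_k=Y_k$ together with $\infty$. Therefore $q_k$ is finite and $q_k<Y_k$.

It follows that $q_k>0$ for all $k\ge1$, and that $Y_k=q_k+1/q_{k+1}$. Summing,
$$\sum_{k=1}^{N}Y_k\ \ge\ \sum_{k=2}^{N}\Bigl(q_k+\frac1{q_k}\Bigr)\ \ge\ 2(N-1).$$
The sequence $Y_k$ has period $L$, so the claim follows as $N\to\infty$. ∎

We now pass from the Maskit embedding to linear slices with small complex lengths.

**Lemma 3.4.** *Let $C\subset\mathbf R^n$ be compact and connected, and suppose that $C+ih/2\subset M$ for a real number $h$. For all large integers $m$ there is $t(m)\in\mathbf C^n$, with $t(m)\to0$, such that*

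1. *$\rho_{t(m),\mu}\in QF$ for all $\mu\in C+ih/2$;*
2. *$\rho_{t(m),\mu}\circ\tau^m=\rho_{t(m),\mu-ih}$ for all $\mu\in\mathbf C^n$.*

*Proof.* Let $M^*$ be the image of $M$ under complex conjugation. For $(a,b)\in M\times M^*$, define $Y,Z$ by $\mu(Y)=a$ and $\mu(Z)=\bar b$. Put $\eta_m=QF(Y,\tau^mZ)$. This depends holomorphically on $(a,b)$, and $\eta_m\circ\tau^m=QF(\tau^{-m}Y,Z)$. We claim that, locally uniformly in $(a,b)$,
$$\eta_m\to\rho_a,\qquad \eta_m\circ\tau^m\to\rho_b. \tag{3.1}$$

Let $(a,b)$ run through a convergent sequence as $m\to\infty$. By 2.1, after passing to a subsequence, both sequences in (3.1) converge in $AH$. The first limit is the holonomy of a univalent structure on the limiting surface $Y$. The second is the complex conjugate of such a holonomy on the limiting surface $Z$.

Consider two adjacent pants groups along $\delta_j$. The representations $\eta_m$ and $\eta_m\circ\tau^m$ can be taken to agree on one of them, and to differ by conjugation by $\eta_m(\delta_j)^m$ on the other. Both groups have non-elementary limits, so $\eta_m(\delta_j)^m$ is bounded. Hence $\delta_j$ is not loxodromic in either limit, and it must be parabolic. Theorem 2.4 now identifies the limits, proving (3.1).

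On any relatively compact open subset of $M\times M^*$, we can therefore write, for large $m$,
$$\eta_m=\rho_{t,\mu},\qquad\eta_m\circ\tau^m=\rho_{t,\mu'} .$$
Here $t\to0$, and the holomorphic map $(a,b)\mapsto(\mu,\mu')$ converges to the identity. For large $m$ it has a continuous right inverse on the compact set $\{(x+ih/2,\,x-ih/2):x\in C\}$.

We obtain a continuous function $t(x)$ on $C$ such that $\rho_{t(x),x+ih/2}$ is quasifuchsian and its composition with $\tau^m$ is $\rho_{t(x),x-ih/2}$. By (2.2) and (2.3),
$$(2m+ih)\sqrt{t_j(x)}\in4\pi i\mathbf Z .$$
As $C$ is connected, $t(x)$ is a constant $t(m)$. This gives (1), and the last relation gives (2). ∎

For $0<h<4$, define the closed set
$$W_h=\bigl\{x+iy:\ y\in[0,h]^n,\ \text{and either } x\in A \text{ or } y\in\partial[0,h]^n\bigr\}.$$

**Proposition 3.5.** *Let $C$ be a compact connected subset of $\mathbf R^n\setminus A$. There is $h\in(0,4)$ with the following property. For every closed ball $B\subset\mathbf C^n$ there is $t$ such that the map $f(\mu)=\rho_{t,\mu}$ is an embedding near $B$, and*
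$$f(C+ih/2)\subset QF,\qquad f(W_h\cap B)\cap AH=\emptyset .$$

*Proof.* By Lemma 3.2 and the openness of $M$, we have $C+ih/2\subset M$ for some $h<4$ close to $4$. Take $t=t(m)$ as in Lemma 3.4. For large $m$, the map $f$ is an embedding near $B$ by 2.3, and the first inclusion holds.

Suppose that the second condition fails for infinitely many $m$. Since $AH$ is closed, Lemma 3.4 (2) gives a point $\mu=x+iy\in W_h$ such that both $\rho_\mu$ and $\rho_{\mu-ih}$ lie in $AH$. The complex conjugate of the latter is $\rho_{x+i(h-y)}$. By Lemma 3.3 we have $0<y_j<h$ for all $j$, so $x\in A$. Apply the inequality of that lemma to $y$ and to $h-y$, and add. This gives $hL\ge4L$, a contradiction. ∎

It remains to find cycles which link $A$.

**Lemma 3.6.** *Let $d=n-1$, or let $g=2$ and $d=1$. The pants decomposition and the standard coordinates can be chosen so that the following holds. For each $r$ there are a compact connected set $C\subset\mathbf R^n\setminus A$, $d$-cycles $\gamma_1,\dots,\gamma_r$ in $C$, and $(n-d)$-chains $\sigma_1,\dots,\sigma_r$ in $\mathbf R^n$ with boundaries in $A$, whose intersection numbers $\gamma_a\cdot\sigma_b$ are $\pm1$ for $a=b$ and $0$ otherwise.*

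*Proof.* Let $d=n-1$, and take any pants decomposition. At $x=0$ the seams form closed curves. If there are several, then by connectedness of $S$ some $\delta_j$ is crossed by two different ones. Changing the pairing across $\delta_j$ merges these two. So we can choose the standard coordinates such that there is a single closed curve at $x=0$.

For $x\in(-1,1)^n\setminus\{0\}$, the joins are a proper subset of those at $0$. Hence $x\notin A$. Let $e_1$ be the first basis vector. Let $\gamma_a$ be the sphere of radius $1/2$ about $2ae_1$, and $\sigma_b$ the segment from $0$ to $2be_1$. These have the required intersection numbers.

To connect the spheres, number the curves so that $\delta_1$ borders two distinct pairs of pants. Then no closed curve of seams crosses only $\delta_1$. For small $\varepsilon>0$, the line $x_2=\dots=x_n=\varepsilon$ therefore avoids $A$. Let $C$ be the union of the spheres and a segment of this line meeting them all.

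Now let $g=2$ and $d=1$. Regard $S$ as the double of a pair of pants, and choose the coordinates so that at $x=0$ each seam is joined to its mirror image. Then $A$ is the union of $\mathbf Z^3$ and the lines on which two coordinates are even integers. Its complement is connected. Take for $\sigma_a$ the square $[0,2]^2\times\{2a\}$. Take for $\gamma_a$ the circle of radius $1/2$ about $(1/2,0,2a)$ in the plane $x_1=1/2$, and join these circles by arcs outside $A$. ∎

## 4. Projective structures with discrete holonomy on a fixed surface

We now reproduce an arbitrary linear slice inside $Q(X)$. Fix $X\in T(S)$ and $\eta\in QF$, and let $\ell^0\in\mathbf C^n$ be the complex lengths of $\eta$. Deforming the pants groups as in 2.3 gives a holomorphic family $\eta_\ell\in QF$ with complex lengths $\ell$ and $\eta_{\ell^0}=\eta$. It is defined near a small closed polydisc $D$ about $\ell^0$. Write $\eta_{\ell,z}$ for the twist $(\eta_\ell)_z$.

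We first describe $X$ by flat pieces, and then build projective pieces of nearly the same shape.

*Flat pants.* Choose a differential on $X$ as in Theorem 2.5, with circumferences $2\pi c_j$. The map from heights to circumferences is continuous and injective, hence open. We may therefore assume that, in each pair of pants $R$, none of the three circumferences is the sum of the other two. The critical graph in $R$ is then trivalent, with two vertices and three edges $e$, of lengths $2\pi a_e>0$.

Attaching three half-infinite cylinders to this graph gives a flat thrice-punctured sphere $R_\infty$. The horizontal rays from the vertices cut it into three strips $\mathbf R\times[0,2\pi a_e]$. Their center lines form an ideal triangulation $\Delta_R$, with one triangle around each vertex. The number $c_j$ is the sum of the $a_e$ over the ends of edges of $\Delta_R$ at the corresponding puncture. Conversely, the $a_e$ are linear combinations of the $c_j$ with coefficients in $\frac12\mathbf Z$.

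At each puncture choose a corner of $\Delta_R$, and hence one horizontal ray. Write the cylinder as $\{\operatorname{Re}u<0\}/2\pi ic_j\mathbf Z$, with this ray as the negative real axis. For $s\in\mathbf C^n$ with all $\operatorname{Re}s_j<0$, truncate the cylinders and glue those on the two sides of $\delta_j$ by
$$u+u'=c_js_j .$$
Mark the resulting surface by using the segment from $u=0$ to $u=c_js_j$ as a path across $\delta_j$, and call it $J(s)\in T(S)$. Then $X=J(s^0)$ for some $s^0$. The map $J$ is injective by the last assertion of Theorem 2.5.

*Projective pants.* For a large integer $N$, choose even integers $k_j=Nc_j+O(1)$. The linear relations above give positive integers $N_e=Na_e+O(1)$ whose sum over the ends of edges at each puncture is the corresponding $k_j$.

Lift $\Delta_R$ to the universal cover of $R$. To each vertex assign the repelling fixed point, under $\eta_\ell$, of the loop which encircles that puncture counterclockwise. Distinct vertices receive distinct points, since $\eta_\ell$ is discrete and faithful. The three points of a triangle determine an oriented circle. Realize the triangle as the ideal triangle which they span in the disc on the left of this circle.

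Normalize the endpoints of an edge $e$ to be $0$ and $\infty$. The corresponding sides of the two adjacent triangles are then rays, which make an angle $\alpha_e$ modulo $2\pi$. This angle is defined for every quasifuchsian representation, and we take the continuous real branch which vanishes on the Fuchsian locus. Insert between the two triangles the strip
$$\{v:\ 0\le\operatorname{Im}v\le\alpha_e+2\pi N_e\},$$
developed by $e^v$. This defines a projective structure $R_N(\ell)$ on the thrice-punctured sphere, continuous in $\ell$, whose holonomy is the restriction of $\eta_\ell$.

Consider the puncture corresponding to $\delta_j$. Use a coordinate $w$ on the Riemann sphere, independent of $N$, in which the vertex of the chosen corner is $0$ and the counterclockwise loop acts by $w\mapsto e^{\ell_j}w$. Near the puncture let $u=\log w$, with a branch on the chosen corner that is independent of $N$. Put
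$$\theta_j=k_j+\frac{\ell_j}{2\pi i}.$$

**Lemma 4.1.** *There is a constant $\kappa$, independent of $N$ and of $\ell\in D$, such that this end of $R_N(\ell)$ contains the cylinder*
$$\{\operatorname{Re}(u/\theta_j)<-\kappa/|\theta_j|\}\big/2\pi i\theta_j\mathbf Z,$$
*developed by $e^u$. On each half-strip met in one turn around the puncture, starting from the chosen corner,*
$$u=v+2\pi i\sum N_{e}+O(1).$$
*Here $v$ is oriented so that $\operatorname{Re}v\to-\infty$ at the puncture, and the sum is over the preceding half-strips of the turn.*

*Proof.* One turn meets a bounded number of corners and half-strips. On each half-strip, $w$ is a Möbius function of $e^v$ which vanishes at $e^v=0$ and does not depend on $N$. Thus, where $\operatorname{Re}v$ is less than a fixed constant, $u-v$ is a constant plus $O(e^{\operatorname{Re}v})$. Crossing a corner changes $u$ by a bounded amount, and crossing a half-strip changes it by $2\pi iN_e+O(1)$. This proves the estimate. It also shows that $u$ is a coordinate on the universal cover of the end, to the left of a curve that is invariant under the deck transformation and lies within a bounded distance of the imaginary axis during the first turn.

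The deck transformation multiplies $w$ by $e^{\ell_j}$, so it is $u\mapsto u+\ell_j+2\pi i(k_j+\nu)$ with $\nu\in\mathbf Z$. The integer $\nu$ is unchanged as the representation is deformed in $QF$. For a Fuchsian representation the corners have angle zero and each strip has angle $2\pi N_e$, so $\nu=0$. The period is therefore $2\pi i\theta_j$. Its real part $\operatorname{Re}\ell_j$ is bounded, so the end contains the stated cylinder for a fixed $\kappa$. ∎

*Gluing.* Choose lifts of the two pants adjacent along $\delta_j$, with their chosen corners at the same lift of $\delta_j$. A counterclockwise loop for one puncture is clockwise for the other. Hence the two vertices are opposite fixed points, and we may use $w$ on one side and $1/w$ on the other. Both cylinders have period $2\pi i\theta_j$.

If $\operatorname{Re}(\omega_j/\theta_j)<-2\kappa/|\theta_j|$ for all $j$, we can truncate the cylinders and glue them projectively by
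$$u+u'=\omega_j .$$
We mark the result in the same way as $J(s)$. The gluing multiplies the developing map of the second pair of pants by $e^{\omega_j}$. So the holonomy of this closed projective surface is $\eta_{\ell,\omega}$.

Choose real numbers $b_j,b_j'$ with $b_j\ell_j^0+2\pi ib_j'=s_j^0$. Note that $b_j<0$. Choose integers $m_j,m_j'$, depending on $N$, with $m_j/k_j\to b_j$ and $m'_j/k_j\to b'_j$. For $z\in\mathbf C^n$ put
$$\omega_j=z_j+m_j\ell_j+2\pi im_j',\qquad s_j(\ell)=b_j\ell_j+2\pi ib_j' .$$
For bounded $z$ we have $\omega_j/\theta_j\to s_j(\ell)$ uniformly, and $\operatorname{Re}s_j(\ell)<0$. The gluing is thus possible for large $N$. It gives a structure $\Sigma_N(\ell,z)\in P(S)$ with
$$\mathrm{hol}\,\Sigma_N(\ell,z)=\eta_{\ell,z}\circ\tau^{m}. \tag{4.1}$$
The map $\Sigma_N$ is a continuous lift of a holomorphic map to $Rep$, so it is holomorphic by Theorem 2.1. Let $X_N(\ell,z)\in T(S)$ be its underlying complex structure.

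**Lemma 4.2.** *As $N\to\infty$, we have $X_N(\ell,z)\to J(s(\ell))$, uniformly for $\ell\in D$ and bounded $z$.*

*Proof.* Let the parameters run through a sequence converging to $(\ell,z)$. Write $X_N$ for the corresponding surfaces, and put $X_\infty=J(s(\ell))$.

The complement of the vertices of the critical graphs in $X_\infty$ is covered by the $n$ open cylinders and by a thin open rectangle along each edge. The surface $X_N$ contains corresponding cylinders and strips. Divide their coordinates $u,v$ by $N$. The periods $2\pi i\theta_j/N$, the gluing constants $\omega_j/N$ and the heights of the strips then converge to those of $X_\infty$. By Lemma 4.1, the transition maps between strips and cylinders converge to those of $X_\infty$, uniformly on compact sets. Being holomorphic, they converge together with their derivatives.

Fix $\varepsilon>0$, and remove from $X_\infty$ the discs of radius $\varepsilon$ about the vertices. Map the cylinders by real affine maps close to the identity, map the rectangles by the identity, and interpolate on the overlaps. For large $N$ this gives an embedding of the remaining surface into $X_N$, whose dilatation tends to $1$. It extends to a homeomorphism respecting the markings.

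Let $\gamma$ be an essential simple closed curve. The family of curves homotopic to $\gamma$ which meet one of the discs has modulus tending to $0$ with $\varepsilon$. The other curves homotopic to $\gamma$ are carried into $X_N$ by the embedding. Hence the extremal lengths satisfy
$$\limsup_{N\to\infty}\operatorname{Ext}_{X_N}(\gamma)\le\operatorname{Ext}_{X_\infty}(\gamma).$$
It follows that $X_N$ is bounded in $T(S)$, and that any limit point $X'$ has $\operatorname{Ext}_{X'}(\gamma)\le\operatorname{Ext}_{X_\infty}(\gamma)$ for every $\gamma$. Kerckhoff's formula [Ke] expresses the Teichmüller distance as $\frac12\log\sup_\gamma\operatorname{Ext}_{X'}(\gamma)/\operatorname{Ext}_{X_\infty}(\gamma)$. Thus $X'=X_\infty$. ∎

**Theorem 4.3.** *Let $X\in T(S)$, let $z\mapsto\eta_z$ be the linear slice through any $\eta\in QF$ for any pants decomposition, and let $B\subset\mathbf C^n$ be a ball. There are holomorphic maps $\psi_N:B\to Q(X)$ and vectors $m(N)\in\mathbf Z^n$, with $|m(N)|\to\infty$, such that*
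$$\mathrm{hol}\bigl(\psi_N(z)\bigr)\circ\tau^{-m(N)}\longrightarrow\eta_z$$
*uniformly on $B$.*

*Proof.* The map $\ell\mapsto J(s(\ell))$ is a uniform limit of holomorphic maps, and it is injective because $b_j\neq0$. So it is biholomorphic near $\ell^0$, where it takes the value $X$.

By Lemma 4.2 and the implicit function theorem, for large $N$ the equation $X_N(\ell,z)=X$ has a holomorphic solution $\ell=\ell_N(z)$ on $B$, with $\ell_N\to\ell^0$ uniformly. Put $\psi_N(z)=\Sigma_N(\ell_N(z),z)$. This is a projective structure on $X$, and (4.1) gives the assertion. ∎

The main theorem now follows.

**Theorem 4.4.** *Let $X$ be any compact Riemann surface of genus $g\ge2$, and let $r$ be a positive integer. Infinitely many components $U$ of $\operatorname{int}K(X)$ satisfy*
$$\operatorname{rank}H_{3g-4}(U;\mathbf Z)\ge r .$$
*If $g=2$, infinitely many components also satisfy $\operatorname{rank}H_1(U;\mathbf Z)\ge r$.*

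*Proof.* Take $d$, $C$, $\gamma_a$ and $\sigma_a$ from Lemma 3.6, and $h$ from Proposition 3.5. In $\mathbf C^n$ consider the cycles and chains
$$\hat\gamma_a=\gamma_a+ih/2,\qquad\hat\sigma_a=\sigma_a+i[0,h]^n .$$
They have complementary dimensions $d$ and $2n-d$. The boundary of $\hat\sigma_a$ lies in $W_h$, and $\hat\gamma_a\cdot\hat\sigma_b=\pm\gamma_a\cdot\sigma_b$.

Let $B$ be a closed ball whose interior contains $C+ih/2$ and all the $\hat\sigma_a$. Let $f(\mu)=\rho_{t,\mu}$ be given by Proposition 3.5, and fix $\mu^0\in C+ih/2$. Up to an affine change of parameter, $f$ is the linear slice through the quasifuchsian representation $f(\mu^0)$. Theorem 4.3 gives holomorphic maps $\psi_N$ from a neighborhood of $B$ to $Q(X)$ such that
$$\mathrm{hol}(\psi_N(\mu))\circ\tau^{-m(N)}\to f(\mu)$$
uniformly. For large $N$ we have the following.

- The map $\psi_N$ is an open embedding of the interior of $B$, since $f$ is an embedding near $B$.
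- The set $\psi_N(C+ih/2)$ has quasifuchsian holonomy, since $QF$ is open. Being connected, it lies in one component $U_N$ of $\operatorname{int}K(X)$.
- No point of $\psi_N(W_h\cap B)$ has holonomy in $AH$, since $AH$ is closed. By Theorem 2.2, this set is disjoint from $U_N$.

The boundary of the compact chain $\psi_N(\hat\sigma_b)$ thus misses $U_N$. Intersection with this chain in $Q(X)\cong\mathbf R^{2n}$ defines a homomorphism $H_d(U_N;\mathbf Z)\to\mathbf Z$. Its value on $\psi_N(\hat\gamma_a)$ is $\pm1$ for $a=b$ and $0$ otherwise. Hence $H_d(U_N;\mathbf Z)$ has rank at least $r$.

It remains to show that infinitely many of the $U_N$ are distinct. Suppose that infinitely many $\psi_N(\mu^0)$ lie in one component of $\mathrm{hol}^{-1}(QF)$, and let $\Phi:QF\to T(S)$ be its map from Theorem 2.3. Put $\chi_N=\mathrm{hol}(\psi_N(\mu^0))$, so that $\Phi(\chi_N)=X$ for these $N$.

Fix a Fuchsian representation $F$. Since $\chi_N\circ\tau^{-m(N)}$ converges in $QF$, the Kobayashi distance between $\chi_N$ and $F\circ\tau^{m(N)}$ is bounded. Hence $\Phi(F\circ\tau^{m(N)})$ is bounded in $T(S)$. But $F\circ\tau^{m(N)}$ leaves every compact subset of the Fuchsian locus, on which $\Phi$ is proper. This contradiction completes the proof. ∎

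**Corollary 4.5.** *For every compact Riemann surface $X$ of genus at least two, infinitely many components of $\operatorname{int}K(X)$ are not contractible. They are not biholomorphic, homeomorphic or homotopy equivalent to any Teichmüller space. The submanifolds of $T(S)\times T(S)$ which represent them in* [ST] *are not graphs over either factor, and are not retracts of the product.*

*Proof.* Teichmüller spaces, their products, and retracts of these products are all contractible. ∎
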